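\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

\title[Where the desert ends]{Where the desert ends: 1-supertransitive subfactors with index less than 8}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which real numbers are indices of 1-supertransitive subfactors. They form an explicit discrete subset of $[3,8)$, together with all of $[8,\infty)$. This follows from a classification: below index $8$ there are exactly $21$ standard invariants of 1-supertransitive subfactors without intermediate subfactors, and all have finite depth. The previous classification reached index $6\frac15$. Instead of enumerating principal graphs, we treat the 2-box space as the adjacency algebra of a strongly regular graph, and compare its local eigenvalues with the gaps in Jones' index theorem.
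\end{abstract}

\maketitle

Subfactor standard invariants are classified up to index $5\frac14$ \cite{JMS,AMP}. More is known about \emph{1-supertransitive} subfactors, by which we mean finite index irreducible subfactors $N\subset M$ for which $M\ominus N$ is a reducible $N$--$N$ bimodule. Morrison and Snyder showed that there are none with index in $(4,5)$ \cite{MS}, and Morrison and Peters showed that there is exactly one standard invariant with index in $(5,3+\sqrt5)$ \cite{MP}. Liu, Morrison and Penneys continued to index $6\frac15$ \cite{LMP}, leaving aside the subfactors of index $6$ with an intermediate subfactor, which are wild. At index $8$ the discreteness must end, because one can tensor a subfactor of index $2$ with an irreducible subfactor of any index at least $4$. In this paper we cover the whole remaining interval.

Call a subfactor \emph{maximal} if it has no proper intermediate subfactor. We will meet the following standard invariants, all of them previously constructed.
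\begin{itemize}
\item $\cG(p,m)$ is the subgroup subfactor of $\Z/m\subset\Z/p\rtimes\Z/m$, with faithful action.
\item $\cR(\Gamma)$ is the reduced subfactor at the depth two vertex of the subfactor with principal graph $\Gamma$. Thus $\cR(A_{\ell-1})$ comes from quantum $SO(3)$, and $\cR(A_6)$ is the example of \cite{MP}.
\item $\mathcal S'$ and its complex conjugate are the two `$\sigma$-braided' examples of \cite{LMP}.
\item $\cC$ comes from the four dimensional representation of $Sp(4)$ at level $3$ \cite{W}.
\item $\cH$ is the subfactor of index $4+\sqrt{13}$ found by Grossman and Snyder in the Haagerup fusion categories \cite{GS}.
\end{itemize}
We write $\varphi=(1+\sqrt5)/2$. Our two main theorems are as follows.

\begin{thm}\label{thm:main}
The standard invariants of maximal 1-supertransitive subfactors with index less than $8$ are exactly the following $21$.
\[
\begin{array}{ll}
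\text{standard invariant}&\text{index}\\ \hline
\cG(3,1)&3\\
\cG(5,1),\ \cG(5,2)&5\\
\cG(7,1),\ \cG(7,2),\ \cG(7,3)&7\\
\cR(A_{\ell-1}),\ 7\le\ell\le15&(1+2\cos\frac{2\pi}{\ell})^2\\
\cR(D_8)&(1+2\cos\frac{\pi}{7})^2\\
\mathcal S'\text{ and its complex conjugate}&3+2\sqrt2\\
\cC&4+2\sqrt3\\
\cH\text{ and its dual}&4+\sqrt{13}
\end{array}
\]
\end{thm}

\begin{thm}\label{thm:indices}
The set of indices of 1-supertransitive $\mathrm{II}_1$ subfactors is
\[
\{3,\,5,\,7,\,4+\sqrt{13},\,3\varphi^2\}\ \cup\ \{(1+2\cos\tfrac{2\pi}\ell)^2:7\le\ell\le15\}\ \cup\ \{8\cos^2\tfrac\pi\ell:\ell\ge4\}\ \cup\ [8,\infty).
\]
\end{thm}

Neither theorem assumes finite depth or amenability. Fourteen of the invariants in Theorem \ref{thm:main} have index greater than $6\frac15$. We do not classify the non-maximal subfactors, nor the maximal ones of index at least $8$. No finite list can reach index $9$, where the $\cR(A_{\ell-1})$ accumulate.

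Our use of intermediate subfactors and of objects of dimension less than $2$ follows \cite{MS,MP}. Our calculations with 2-boxes are close to those of Bisch, Jones and Liu \cite{BJ1,BJ2,BJL,L}, who assume a small 3-box space or a Yang--Baxter relation. We obtain control of the 3-boxes from the index alone, by adapting the analysis of subconstituents of strongly regular graphs due to Cameron, Goethals and Seidel \cite{CGS}.

In \S\ref{sec:background} we collect background and introduce the local operator. In \S\ref{sec:reduction} we reduce to a three dimensional 2-box space. The two vertices at depth two are then either dual to each other (\S\ref{sec:nonselfdual}) or self-dual (\S\ref{sec:selfdual}). The main theorems are assembled in \S\ref{sec:proofs}. Some of the results we quote were proved by computer, but the arguments given here need only a pocket calculator.

\section{Bimodules and 2-boxes}\label{sec:background}

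\subsection{Dimensions}
We work with finite index bimodules between $\mathrm{II}_1$ factors. We write $+$ for direct sum, juxtaposition for tensor product, $=$ for isomorphism, and $\ip{U,V}$ for $\dim\Hom(U,V)$. The statistical dimension is $d$. By Jones' theorem \cite{J}, a nonzero bimodule of dimension less than $2$ is simple and has dimension $2\cos(\pi/\ell)$. The three smallest dimensions are therefore $1$, $\sqrt2$ and $\varphi$. We use this, and Frobenius reciprocity, without comment.

A simple bimodule $U$ gives an irreducible subfactor of index $d(U)^2$, with algebra (Q-system) $U\bar U$. Intermediate subfactors correspond to subalgebras of $U\bar U$, and to factorizations $U=U_1U_2$. For our subfactor $N\subset M$ we put
\[
X={}_NL^2(M)_M,\qquad A=X\bar X,\qquad A'=\bar XX,\qquad \delta=d(X),\qquad n=\delta^2 .
\]
The \emph{weight} of a bimodule $U$ is $w(U)=d(U)/\delta$.

\begin{lem}\label{lem:basic}
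Let $U$ be simple.
\begin{enumerate}
\item If $UX$ is reducible, then $\bar UU$ contains a nontrivial summand of $A$. Likewise if $\bar XU$ is reducible then $U\bar U$ contains one, and if $U\bar X$ is reducible then $\bar UU$ contains a nontrivial summand of $A'$.
\item If $H$ is a group of invertible bimodules with $hU=U$ for all $h\in H$, then $U=WU_1$ with $W\bar W=\sum_{h\in H}h$. The same holds on the right.
\item If $N\subset M$ is maximal, then $A$ lies in the tensor category generated by any one of its nontrivial summands.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), $\ip{UX,UX}=\ip{\bar UU,A}$, and the other cases are similar. For (2), each $h$ occurs once in $U\bar U$, and their sum is a subalgebra. For (3), the summands of $A$ lying in that category form a subalgebra.
\end{proof}

For simple $V$, let $V^{(j)}$ denote the Jones--Wenzl summand of an alternating product of $j$ copies of $V$ and $\bar V$. If $d(V)<2$, each component of the bipartite graph of left multiplication by $V$ and $\bar V$ is an ADE Dynkin diagram, since dimensions give a positive eigenvector with eigenvalue $d(V)$. The next lemma is the `tadpole' argument of \cite{MS,MP}.

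\begin{lem}\label{lem:tadpole}
Suppose $1<d(V)<2$ and $U'\subset VU$, where $U$ and $U'$ are simple of equal dimension. Then $d(V)=2\cos\frac\pi{2k+1}$ for some $k\ge2$, and $U=V^{(k-1)}U_0$ for some simple $U_0$. In particular $d(V)\ne\sqrt2$.
\end{lem}

\begin{proof}
Cut the Dynkin diagram at the edge from $U$ to $U'$, and join two copies of the part containing $U$ along that edge. The new graph still has a positive eigenvector with eigenvalue $d(V)$. It is therefore a Dynkin diagram with a symmetry reversing an edge, so it is $A_{2k}$. Take $U_0$ to be its end vertex.
\end{proof}

\subsection{Earlier results}
We will use five published results.

\begin{fact}[\cite{JMS,MS,IMPPS,MP,LMP}]\label{fact:known}
A 1-supertransitive subfactor with index at most $6\frac15$ is either non-maximal, with index $4$, $3+\sqrt5$ or $6$, or has one of the seven standard invariants in Theorem \ref{thm:main} with index at most $6\frac15$.
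\end{fact}

A principal graph is \emph{stable at depth $k$} if the edges between depths $k$ and $k+1$ are simple and pairwise disjoint.

\begin{fact}[{\cite[Theorem 4.5]{P95}, \cite{BP}}]\label{fact:stable}
Suppose the index is greater than $4$ and the principal graph truncated to depth $k+1$ is not a path. If both principal graphs are stable at depth $k$, they are stable at every greater depth.
\end{fact}

\begin{fact}[\cite{BJ1,BJ2,BJL}]\label{fact:BJL}
A subfactor planar algebra generated by a nontrivial 2-box, with 3-box space of dimension at most $14$, is Fuss--Catalan, $\cG(3,1)$, $\cG(5,2)$, $\cR(A_6)$, or comes from quantum $Sp(4)$. In the last case $\delta=q^4+q^2+q^{-2}+q^{-4}$, where $q\ge1$ or $q=e^{\pi i/l}$ with $l\ge12$ even. Only $l=12$, which is $\cC$, gives index less than $8$.
\end{fact}

\begin{fact}[\cite{MPS}]\label{fact:trivalent}
Let $P$ be a simple self-dual bimodule with $\ip{PP,P}=1$, $\ip{PP,PP}\le3$, and a nonzero rotationally invariant vertex $PP\to P$. Then the vertex generates quantum $SO(3)$. In particular, a multiple of it makes $1+P$ an algebra.
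\end{fact}

\begin{fact}[{\cite{Ha,AH}, \cite[Theorem 1.2]{GS}}]\label{fact:GS}
Up to duality, the Haagerup subfactor has the only finite depth standard invariant of index $(5+\sqrt{13})/2$. Let $\cH_1$ be its even part with four simple objects. Exactly one standard invariant of index $4+\sqrt{13}$ has principal even part $\cH_1$. This is $\cH$.
\end{fact}

\subsection{The local operator}
Let $m\colon AA\to A$ be the multiplication, normalized by $mm^*=n$, and let $e\in\End(A)$ be the Jones projection. The convolution $x*x'=m(x\otimes x')m^*$ on $\End(A)$ has unit $e$, preserves positivity, and satisfies $1*x=\Tr(x)1$. Here $\Tr$ is the unnormalized trace. Write $\bar x$ for the contragredient of $x$, and $\hat x$ for $\delta$ times its one-click rotation. Then $x\mapsto\hat x$ is an algebra isomorphism from $(\End(A),*)$ to $\End(A')$. The operator $\hat x$ acts on $1\subset A'$ by $\Tr(x)$, and $\Tr(\hat x)=n\Tr(ex)$.

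Suppose for the rest of this subsection that
\begin{equation}\label{eq:rank3}
A=1+P+Q,\qquad A'=1+P'+Q',
\end{equation}
with $P\ne Q$ and $P'\ne Q'$ simple. Call their dimensions $a,b,a',b'$ and their projections $p,q,p',q'$. Write $X\bar XX=3X+E$. On $E$ we have $p\otimes1+q\otimes1=1=1\otimes p'+1\otimes q'$.

For $V\in\{P,Q\}$ and $V'\in\{P',Q'\}$, define the \emph{corner} $Z_{VV'}$ to be the intersection of $VX$ and $XV'$ inside $E$. By the structure theory of two projections in $\End(E)$, there is a bimodule $Y$, the \emph{generic part}, such that
\begin{equation}\label{eq:corners}
VX=X+Y+Z_{VP'}+Z_{VQ'},\qquad XV'=X+Y+Z_{PV'}+Z_{QV'} .
\end{equation}
Put $y=w(Y)$. The corners have total weight $n-3-2y$. If $T$ is a simple summand of $Y$, then $T\bar X\supset P+Q$, so
\begin{equation}\label{eq:genericweight}
w(T)=1-1/n\quad\text{or}\quad w(T)\ge1 .
\end{equation}

For $x\in\End(A)$ with $\hat x$ self-adjoint, the \emph{local operator} is
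\[
L=(p\otimes1)(1\otimes\hat x)(p\otimes1)\in\End(PX).
\]
We use the trace $\tr=\Tr/\delta$ on $\End(PX)$, so that the trace of a projection is the weight of its range.

\begin{lem}\label{lem:local}
The operator $L$ acts on $X\subset PX$ by the coefficient of $p$ in $p*x$, and
\[
\tr L=a\Tr(ex),\qquad \tr L^2=\Tr\big((p*\bar p)\,x\bar x\big).
\]
If $\hat x$ has eigenvalues $\theta\neq\tau$ on $P'$ and $Q'$, then $L$ acts by $\theta$ on $Z_{PP'}$, by $\tau$ on $Z_{PQ'}$, and has eigenvalues strictly between $\theta$ and $\tau$ on $Y$.
\end{lem}

\begin{proof}
Under $\Hom(X,X\bar XX)\cong\End(A)$, the operators $p\otimes1$ and $1\otimes\hat x$ become multiplication by $p$ and convolution by $x$. This gives the first claim. Closing the rightmost strand gives $\tr L$. In the closed diagram for $\tr L^2$, drawn on the sphere, the leftmost strand joins the two copies of $p$ into $p*\bar p$, and the rightmost strand joins the two copies of $x$ into $x\bar x$. The last claim holds because $1\otimes\hat x=\tau+(\theta-\tau)(1\otimes p')$ on $E$.
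\end{proof}

\section{Reduction to two vertices at depth two}\label{sec:reduction}

From here to the end of \S\ref{sec:selfdual}, we assume that $N\subset M$ is maximal and 1-supertransitive, with $6.2<n<8$. The list in Theorem \ref{thm:main} is closed under duality, so we may exchange $A$ and $A'$ whenever convenient.

\begin{lem}\label{lem:small}
If $A$ has a nontrivial summand of dimension less than $2$, the standard invariant is $\cG(7,1)$.
\end{lem}

\begin{proof}
Let $V$ be that summand. If $V$ is invertible, then by maximality all summands are invertible. The subfactor is then a crossed product by a group of order $n$, so $n=7$. Otherwise Lemma \ref{lem:tadpole} gives $X=V^{(k-1)}X_0$, and $X_0$ is invertible by maximality. Then $n=(2\sin\frac\pi{4k+2})^{-2}$. This is less than $5.1$ for $k\le3$ and greater than $8.2$ for $k\ge4$.
\end{proof}

We may now assume that every nontrivial summand of $A$ or $A'$ has dimension at least $2$. Each of $A$ and $A'$ then has two or three nontrivial summands, counted with multiplicity.

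\begin{lem}\label{lem:frobenius}
Suppose $n=7$ and $H$ is a group of invertible bimodules of order $j\in\{2,3\}$. Suppose that every nontrivial summand $P$ of $A$ has dimension $j$, and that $P\bar P$ is the sum of $\sum_{h\in H}h$ and simple objects of dimension $j$. Then the standard invariant is $\cG(7,j)$.
\end{lem}

\begin{proof}
Choose $W$ with $W\bar W=\sum_{H}h$, by Lemma \ref{lem:basic}(2). For each $P$ we have $\ip{\bar WP,\bar WP}=j$, so $\bar WP$ has $j$ simple summands $U$. Each satisfies $WU\supset P$, so $d(U)\ge\sqrt j$. Since $d(\bar WP)=j\sqrt j$, equality holds and $P=WU$.

Now $\bar UU\subset\bar PP$ has dimension $j$, so it equals $\sum_Hh$. Hence $\ip{UW,UW}=j=d(UW)$, and $UW$ is a sum of invertibles. So is $\bar WW$, for the same reason. Thus $\bar WAW$ is a sum of invertibles. Since $\ip{W\bar W,A}=1$, the bimodule $\bar WX$ is simple. It therefore comes from a crossed product by a group of order $7j$, in which $N$ corresponds to a subgroup of order $j$. The group is nonabelian because $P$ is not invertible.
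\end{proof}

\begin{prop}\label{prop:three}
If $A$ has three nontrivial summands, the standard invariant is $\cG(7,2)$.
\end{prop}

\begin{proof}
Let $P$ be a smallest one, with dimension $a\in[2,7/3)$. Since $PX\supsetneq X$, we have $\bar PP=1+Q+R$ for a nontrivial summand $Q$ of $A$. Here $a\le d(Q)<7-2a\le3$, so $R\ne0$. Thus $\bar P$ is 1-supertransitive with index $a^2<5.45$, and Fact \ref{fact:known} leaves four cases.

If $a^2=5$, the summands of $\bar PP$ have dimension at most $2$, which is less than $a$. If $\bar P$ gives $\cR(A_6)$, then $A$ lies in the even part of $A_6$ by Lemma \ref{lem:basic}(3). That forces $A=1+3P$, although $\ip{PX,X}\le a<3$. If $a^2=3+\sqrt5$, then $1.8<d(R)<1.95$. So $\bar PP$ has no subalgebra of dimension $2$ or $\varphi^2$, contrary to Fact \ref{fact:known}.

Hence $a=2$, $d(Q)=2$ and $R=g$ is invertible. Then $g^2=1$ and $gQ=Q=\bar Q=Qg$. As $g\not\subset A$, it follows that $QX=X+gX=QgX$. So for every $U$ in the category generated by $Q$, the bimodule $UX$ is a sum of copies of $X$ and $gX$. That category therefore has integer dimensions, and its only invertible objects are $1$ and $g$. It contains $A$, so all three summands have dimension $2$ and $n=7$. The argument above now applies to each of them, with the same $g$, and Lemma \ref{lem:frobenius} finishes the proof.
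\end{proof}

In the remaining cases $A$ and $A'$ both have two nontrivial summands. Since $\dim\End(A)=\dim\End(A')$, either \eqref{eq:rank3} holds, or $A=1+2P$ and $A'=1+2P'$.

\begin{prop}\label{prop:double}
The case $A=1+2P$, $A'=1+2P'$ does not occur.
\end{prop}

\begin{proof}
Here $a=d(P)\in(2.6,3.5)$. Write $PP=1+kP+R$ with $P\not\subset R$. Then $\ip{PX,X}=2$ and $\ip{PX,PX}=1+2k$, so $k\in\{2,3\}$.

If $k=3$, then $d(R)=a^2-3a-1<1$, so $R=0$ and $a=(3+\sqrt{13})/2$. Now $PX=2X+Y_1+Y_2+Y_3$ and $PA=2A+3P$. So $Y_i\bar X=P$, and $d(Y_i)=a/\delta$ lies strictly between $1$ and $\sqrt2$, which is impossible.

Thus $k=2$, and $PX=2X+Y$ with $Y$ simple. The same holds for the dual, so both principal graphs are stable at depth $2$. But $Y\bar X=PA-2A=P+2R$, and $d(R)=a^2-2a-1>0$. This contradicts Fact \ref{fact:stable}.
\end{proof}

From now on \eqref{eq:rank3} holds. The contragredient commutes with rotation, so $P$ and $Q$ are self-dual if and only if $P'$ and $Q'$ are.

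\section{Two dual vertices}\label{sec:nonselfdual}

\begin{prop}\label{prop:tournament}
If $Q=\bar P$, the standard invariant is $\cG(7,3)$.
\end{prop}

\begin{proof}
All four dimensions equal $a=(n-1)/2\in(2.6,3.5)$. Convolution is commutative, because $\End(A')$ is. Taking traces gives
\[
p*\bar p=ae+\tfrac{a-1}2(p+\bar p),\qquad p*p=\tfrac{a-1}2p+\tfrac{a+1}2\bar p .
\]
So $\bar PP\supset A$. Since $a^2<1+4a$, we get $\ip{\bar PP,A}=3$. Hence $PX=X+Y_1+Y_2$ with $Y_1\neq Y_2$ simple, of weights $y_1,y_2$.

We claim that $y_i\ge1$. The bimodule $Y_i\bar X$ is reducible, as otherwise $d(Y_i)=a/\delta\in(1,\sqrt2)$. So $\bar Y_iY_i$ contains one of $P'$ and $\bar P'$, and hence both. Thus $d(Y_i)^2\ge n$. As $y_1+y_2=a-1$, we have $1\le y_i<1.5$.

Apply Lemma \ref{lem:local} with $x=i(p-\bar p)$. The eigenvalues of $\hat x$ on $P'$ and $Q'$ are $\pm\delta$, and $L$ vanishes on $X$. Its eigenvalues $\eta_i$ on $Y_i$ satisfy
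\[
y_1\eta_1+y_2\eta_2=0,\qquad y_1\eta_1^2+y_2\eta_2^2=a(a-1).
\]
Hence $\eta_1^2=ay_2/y_1<n$, and likewise $\eta_2^2<n$. So both $Y_i$ lie in the generic part, and $\bar PX=PX$. It follows that $\ip{PP,A}=3$. Since $\ip{PP,P}=1$, we obtain
\[
PP=P+2\bar P+S,\qquad d(S)=a(a-3)<1.75 .
\]

Suppose $S\ne0$. Then $SX$ is simple by Lemma \ref{lem:basic}(1). As $S\subset PA$, it is one of the $Y_i$, so $d(S)<1.5$. Since $P\subset S\bar P$, Lemma \ref{lem:tadpole} shows that $S$ is invertible, and then $\bar P=\bar SP$. Therefore $\bar PP=1+\bar SP+2\bar S\bar P$. This is impossible, because $\bar PP$ contains each of $P$ and $\bar P$ exactly once.

So $a=3$, $n=7$ and $y_1=y_2=1$. By dimension, $Y_i\bar X=P+\bar P+g_i$ with $g_i$ invertible. Expanding $PA=\bar PA=A+Y_1\bar X+Y_2\bar X$ gives $P\bar P=\bar PP=1+g_1+g_2+P+\bar P$. Now apply Lemma \ref{lem:frobenius}.
\end{proof}

\section{Two self-dual vertices}\label{sec:selfdual}

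\subsection{Parameters}
Now let all four summands be self-dual. As for a strongly regular graph, we can write
\[
p*p=ae+\lambda p+\mu q,\qquad p*q=vp+uq,
\]
where
\begin{equation}\label{eq:uv}
u=a-\mu,\qquad v=a-1-\lambda,\qquad va=\mu b .
\end{equation}
The coefficients are nonnegative, and a nonzero coefficient forces the corresponding summand to appear in the tensor product. Neither $1+P$ nor $1+Q$ is a subalgebra, so $\mu,u,v>0$. Call $P$ \emph{triangle-free} if $\lambda=0$, and use the same term for $Q$, $P'$ and $Q'$.

On $P'+Q'$ we have $1+\hat p+\hat q=0$. The eigenvalues of $\hat p$ there are thus the roots $\theta>0>\tau$ of
\begin{equation}\label{eq:quadratic}
\xi^2-\lambda\xi=a-\mu(\xi+1).
\end{equation}
In particular $u=-\theta\tau$ and $v=-(\theta+1)(\tau+1)$. Choose the names so that $\theta$ belongs to $P'$, and put $\Delta=\theta-\tau$. From $\Tr\hat p=0$ and $\Tr\hat p^2=na$ we get
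\begin{equation}\label{eq:eigenvalues}
\theta=\frac{b'\Delta-a}{n-1},\qquad\tau=-\frac{a'\Delta+a}{n-1},\qquad\Delta^2=\frac{nab}{a'b'} .
\end{equation}

Let $L$ be the local operator for $x=p$. By Lemma \ref{lem:local}, on the complement of $X$ in $PX$ we have
\begin{equation}\label{eq:moments}
\tr1=a-1,\qquad\tr L=-\lambda,\qquad\tr L^2=\lambda(a-\lambda),\qquad\tr\big((\theta-L)(L-\tau)\big)=uv ,
\end{equation}
where the last identity follows from the first three.

\begin{lem}\label{lem:ybound}
Let $\kappa=(a-b)/(n-1)$ and $\kappa'=(a'-b')/(n-1)$. Then
\[
\sqrt{1+y}\ \ge\ \frac{n+1}{2\delta}\sqrt{(1-\kappa^2)(1-\kappa'^2)}-\kappa\kappa' .
\]
\end{lem}

\begin{proof}
The operator $(\theta-L)(L-\tau)$ vanishes on the corners and is at most $\Delta^2/4$ on $Y$. So $y\ge4uv/\Delta^2$. Expressing $u$ and $v$ through $\theta$ and $\tau$ gives
\[
\Delta^2+4uv=(u+v+1)^2,\qquad 2(u+v+1)=\Delta^2+1-(\theta+\tau+1)^2 .
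\]
Thus $\sqrt{1+y}\ge(u+v+1)/\Delta$. Finally, \eqref{eq:eigenvalues} gives $\theta+\tau+1=-\kappa-\kappa'\Delta$ and $\Delta^2(1-\kappa'^2)=n(1-\kappa^2)$. Substituting these yields the claim.
\end{proof}

\subsection{A triangle-free vertex}
Suppose one of the four summands is triangle-free. After dualizing and renaming, it is $P$. Then $\tr L^2=0$, so $L=0$ (compare \cite[\S3]{BJL}), and $PX$ contains no corner. Put $Z_1=Z_{QP'}$ and $Z_2=Z_{QQ'}$, with weights $z_1,z_2$. Then
\[
PX=X+Y,\qquad QX=X+Y+Z_1+Z_2,\qquad XP'=X+Y+Z_1,\qquad XQ'=X+Y+Z_2 .
\]
So $y=a-1$. By \eqref{eq:uv}--\eqref{eq:eigenvalues},
\begin{equation}\label{eq:z}
\begin{gathered}
\mu b=a(a-1),\qquad \Delta^2=\mu^2+4(a-\mu),\\
z_1+z_2=b-a,\qquad z_1-z_2=a'-b'=\frac{a(a+\mu-3)}\Delta .
\end{gathered}
\end{equation}
Write $PP=1+Q+R$ and $PQ=P+Q+S$. Then
\begin{equation}\label{eq:YX}
Y\bar X=PA-A=P+Q+R+S .
\end{equation}

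\begin{prop}\label{prop:sp4}
If $R\ne0$, the standard invariant is $\cC$.
\end{prop}

\begin{proof}
First, $d(R)\ge a-1$. Indeed, if $Y$ is simple then $RX\supset Y$ by \eqref{eq:YX}. If it is not, then $\ip{PP,A}\ge3$, so $R$ contains $P$ or $Q$, and $b\ge a$. Hence $b\le a^2-a$, that is, $\mu\ge1$. Also $\mu\le a-1<2.5$, since $b\ge a$. Therefore $\Delta^2=4a-4+(\mu-2)^2\le4a-3$, and \eqref{eq:z} gives
\[
z_1-z_2\ge\frac{a(a-2)}{\sqrt{4a-3}}\ge0,\qquad z_1+z_2\le\min\{a(a-2),\,7-2a\}.
\]
The resulting upper bound for $2z_2$ is less than $1.1$. To see this, use the first entry of the minimum for $a\le2.65$ and the second for $a\ge2.65$; in each range the worst case is $a=2.65$. Thus $d(Z_2)^2<2.42$.

If $Z_2\ne0$, Lemma \ref{lem:basic}(1) shows that $Z_2\bar X$ and $\bar XZ_2$ are simple, so they are $Q$ and $Q'$. Then $b=b'$, so $z_1=0$, contradicting $z_1\ge z_2>0$. Hence $Z_2=0$.

Abbreviate $p\otimes1$ and $1\otimes q'$ to $p$ and $q'$. On $E$ neither projection has a corner, and $L=0$. So $pq'p=cp$ and $q'pq'=cq'$ on $E$, where $c=\theta/\Delta$. The remaining summand $\End(3X)$ of the 3-box space is spanned by diagrams containing at most two 2-boxes. Thus triangular faces of either shading can be removed from diagrams labelled by $p$, as can faces with fewer sides. By Euler's formula, a 3-box diagram with no such faces has at most two vertices, and these diagrams span a space of dimension at most $14$ \cite[\S2.3]{BJL}. Fuss--Catalan planar algebras have intermediate subfactors. So by Fact \ref{fact:BJL} the planar subalgebra generated by $p$ is $\cC$.

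It remains to see that this subalgebra is everything. We have $a=\delta=1+\sqrt3$, $b=2+\sqrt3$ and $z_1=1$. The even part of $\cC$ has simple objects $1,J,P,JP,Q,JQ$, with $J$ invertible and
\[
JZ_1=Z_1,\qquad PP=1+Q+JP,\qquad QQ=1+P+JP+Q+JQ .
\]
These six objects remain simple as bimodules. Each simple summand $T$ of $Z_1$ has $T\bar X\supset Q$, so $d(T)\ge b/\delta>1$. As $d(Z_1)<2\sqrt2$, the bimodule $Z_1$ is simple. Since $1+J\subset Z_1\bar Z_1$, we get $J\ne1$. The fusion rules above then show $JP\ne P$ and $JQ\ne Q$. So the six objects remain distinct, and all box spaces agree with those of $\cC$.
\end{proof}

\begin{prop}\label{prop:haagerup}
If $R=0$, the standard invariant is $\cH$.
\end{prop}

\begin{proof}
Now $b=a^2-1$, $n=a^2+a$ and $\mu=a/(a+1)$. So $2<a<2.373$, and $Y$ is simple because $\ip{PP,A}=2$. Put $\epsilon=a^2-a-3\in(-1,0.26)$ and $\sigma=\sqrt{4a+5}>3.6$. Then \eqref{eq:z} becomes
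\[
z_1,z_2=1+\tfrac\epsilon2(1\pm\sigma^{-1})>0 .
\]
The bimodule $S=PPP-2P-Q$ is self-dual, and its dimension $s=a^3-a^2-2a+1$ lies in $(1,4)$.

\step{The bimodule $S$ is simple.} Let $T$ be a simple summand. Since $PT\supset Q$, we have $d(T)\ge b/a>a-1$. So $TX\supsetneq Y$, and $\bar TT$ contains $P$ or $Q$. We cannot have $\bar TT=1+P$, because the multiplication of that algebra would give $P\subset PP$. Thus $d(T)^2\ge\min\{2+a,1+b\}>4$, and $s<4$ forces $T=S$. Moreover $S\ne Q$, since $ab<a+2b$.

\step{The index.} We have $QQ=PPQ-Q=1+P+Q+S+PS$. Together with \eqref{eq:YX} this gives
\begin{equation}\label{eq:ZX}
(Z_1+Z_2)\bar X=QA-A-Y\bar X=Q+S+PS .
\end{equation}
Both $Z_i\bar X$ contain $Q$, so one of them contains $Q+S$. The complement has dimension
\[
nz_i-b-s=\frac{a\epsilon}2\big[(a+1)(1\pm\sigma^{-1})-2\big].
\]
The bracket lies in $(0.16,2.32)$, so this dimension is less than $1$ and must vanish. Hence $\epsilon=0$, that is, $a=(1+\sqrt{13})/2$. It follows that
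\[
b=a+2,\qquad s=a'=b'=a+1,\qquad z_1=z_2=1,\qquad n=2a+3=4+\sqrt{13}.
\]

\step{The even part.} Write $PS=Q+S_2$, so that $d(S_2)=a+1$. Suppose $S_2$ has a simple summand $T$ with $d(T)<a$. Then $T\bar T\not\supset Q$, so $PT$ is simple and equals $S$. This gives $d(T)=1+1/a\in(\sqrt2,\varphi)$, which is impossible. As $a+1<2a$, the bimodule $S_2$ is simple.

For some $i$ we have $Z_i\bar X=Q+S$. This $Z_i$ is simple, since each of its summands contributes a copy of $Q$. So $SX\supsetneq Y+Z_i$, and
\[
3\le\ip{SS,A}=1+\ip{PS,S}+\big(\ip{PS,PS}-1\big)=2+\ip{S_2,S}.
\]
Therefore $S_2=S$, and the even part has exactly the simple objects $1,P,Q,S$. By \eqref{eq:ZX}, $Z_1\bar X=Z_2\bar X=Q+S$. So $Z_1$ and $Z_2$ are simple, each occurs once in $QX$, and $SX=Y+Z_1+Z_2$. The odd vertices are thus $X,Y,Z_1,Z_2$.

\step{Recognition.} Expanding $PPX$, $PQX$ and $PPY$ in turn gives
\[
PY=X+Z_1+Z_2,\qquad PZ_1+PZ_2=2Y+Z_1+Z_2,\qquad QY=X+2Y+Z_1+Z_2 .
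\]
Hence $\ip{\bar XY,\bar XY}=3$ and $\ip{\bar XY,\bar XZ_i}=2$. So $\bar XY=P'+Q'+S'$ with $S'$ simple of dimension $a+1$. Each $\bar XZ_i$ contains just one copy of just one of $P',Q'$, so it also contains $S'$. What remains has dimension $1$. Thus $Z_i=Xg_i$ with $g_i$ invertible.

The map $g\mapsto Xg$ from invertible objects of the dual even part to odd vertices of weight $1$ is injective. So these objects form a group of order $3$, and it fixes $Y$. By Lemma \ref{lem:basic}(2), $Y=X_1W$ with $d(W)^2=3$, and
\[
d(X_1)^2=(a-1)^2n/3=a+2=(5+\sqrt{13})/2 .
\]
(A factorization of this kind also underlies the construction in \cite{GS}.) Now $X_1\bar X_1\subset Y\bar Y$, so $X_1\bar X_1=1+S$ by dimension. Since $P\subset SS$, it generates our even part. By Fact \ref{fact:GS} the even part is $\cH_1$, and the standard invariant is $\cH$.
\end{proof}

\subsection{No triangle-free vertex}
Suppose finally that none of the four summands is triangle-free. The square of each then contains $A$ or $A'$. So each has dimension either equal to $\delta$ or at least $\sqrt{n+1}$.

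Let $\nu\colon PP\to P$ be the restriction of $m$. It is rotationally invariant, and $\nu\nu^*=\lambda$. A multiple of $\nu$ makes $1+P$ an algebra exactly when
\begin{equation}\label{eq:assoc}
\nu(\nu\otimes1)+c\,(\ev\otimes1)=\nu(1\otimes\nu)+c\,(1\otimes\ev)
\end{equation}
for some scalar $c$. Capping off two strands shows that $c=\lambda/(a-1)$.

\begin{prop}\label{prop:so3}
If one of the four summands has dimension $\delta$, the standard invariant is $\cR(D_8)$ or $\cR(A_{\ell-1})$ with $9\le\ell\le15$.
\end{prop}

\begin{proof}
We may assume that $PP=1+P+Q$. By Fact \ref{fact:trivalent}, $1+P=\bar UU$ for a simple $U$ of index $1+\delta<4$. So $\delta=1+2\cos(2\pi/\ell)$ with $9\le\ell\le15$. The principal graph of $\bar U$ is $A_{\ell-1}$, $D_6$, $D_8$ or $E_6$, and we have $U^{(2)}=P$ and $U^{(4)}=Q$. As $Q$ is simple, $D_6$ and $E_6$ are excluded. In the other cases $U^{(6)}$ has no summand in common with $A$. Consequently
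\[
\ip{U^{(j)}X,U^{(j)}X}=\ip{1+U^{(2)}+\dots+U^{(2j)},A}=2,\,3,\,3\qquad\text{for }j=1,2,3 .
\]

Consider the Dynkin diagram of left multiplication by $U$ and $\bar U$ containing $X$. The first two values say that $X$ has two neighbours $X_1,X_2$, and that two vertices lie at distance two from $X$. Next, $U^{(3)}X$ is the sum of $\sum_i(\deg X_i-1)X_i$ and the vertices at distance three. So the third value says that both $X_i$ have degree $2$, and that only one vertex lies at distance three. Hence some vertex $X_0$ at distance two is a leaf, and $X=PX_0$. By dimension $X_0$ is invertible, so $X$ has the same standard invariant as $P$.
\end{proof}

\begin{prop}\label{prop:none}
The four summands cannot all have dimension at least $\sqrt{n+1}$.
\end{prop}

\begin{proof}
Suppose they do, and arrange that $a$ is the least of the four dimensions. Then $2a+1\le n\le a^2-1$, so $n>6.46$. Write $PP=A+R$ and $r=d(R)=a^2-n\ge1$. With $k=1-2a/(n-1)$, Lemma \ref{lem:ybound} gives
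\begin{equation}\label{eq:yk}
1+y\ \ge\ \frac{\big(n+1-k^2(\delta+1)^2\big)^2}{4n}.
\end{equation}

\step{Step 1: for each simple summand $U$ of $E$, both $U\bar X$ and $\bar XU$ are reducible.}
Otherwise one of the four summands has dimension $d(U)\delta$. Then $d(U)>1$, so $d(U)\ge\sqrt2$ and $n-1\ge\sqrt{2n}+\sqrt{n+1}$. This is false for $n<8$. By Lemma \ref{lem:basic}(1), it follows that
\[
w(U)\ge\zeta:=\sqrt{(1+a)/n}>0.7 .
\]

\step{Step 2: $r\ge2$.}
Since $a\ge\sqrt{n+1}$, the quantity $k^2(\delta+1)^2$ is less than $0.05$ if $n\le7$, and less than $0.3$ if $7<n<8$. In both cases \eqref{eq:yk} gives $y>1$.

Suppose $r<2$. Then $R$ is simple and $\ip{PX,PX}=3$. Also $r^2<1+a$: this is clear if $a\ge3$, and otherwise $r\le a^2-2a-1<a-1$. So $RX$ is simple. Since $R\subset PA$ and $R\not\subset A$, we get $PX=X+RX+T$ with $T$ simple and
\[
w(T)=a-1-r=\sqrt{n+r}-1-r .
\]
If $r\ge\sqrt2$, this is less than $0.66$, contradicting Step 1. So $r=1$ and $w(T)=a-2<1$. As $y>1$, we must have $Y=RX+T$, and \eqref{eq:genericweight} gives $a=3-1/n$. The corners in $QX$ then have total weight $b-a=a^2-2a-2\in(0.4,0.52)$. This again contradicts Step 1.

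\step{Step 3: the corners have at most two simple summands in total.}
We now have $a^2\ge n+2\ge2a+3$, so $a\ge3$ and $n\ge7$. Moreover $k<1-2\sqrt{10}/7$, so $k^2(\delta+1)^2<0.137$. Hence
\begin{equation}\label{eq:sharp}
y>\frac n4-0.546,\qquad \zeta>\sqrt{\frac{1+\sqrt{10}}8}>0.72 .
\end{equation}
The total weight $n-3-2y$ of the corners is less than $2.1$, and so less than $3\zeta$.

\step{Step 4: $Y$ is simple.}
It is nonzero, so suppose it is reducible. Then $y\ge12/7$ by \eqref{eq:genericweight}.

If $PX$ contains a corner, then $a>1+12/7+0.72>3.43$ and $\ip{PP,A}\ge4$. So $R$ contains $P$ or $Q$. The complement is nonzero, because $r>3.76$ and $b<3.57$. But its dimension is at most $a^2-3a-1<1$. Hence $PX=X+Y$.

If $b>a$, then $b-a\ge\zeta$, so $a^2\ge n+2>2a+3.72$. This gives $a>3.17$ and $n>2a+1.72>8$. Hence $b=a$ and $QX=PX$. The equality $\ip{PX,QX}=\ip{QX,QX}$ now reads $\ip{PP,Q}=1+\ip{QQ,Q}\ge2$. Thus $\ip{PP,A}\ge4$. Since $y<2.5<3(1-1/n)$, the bimodule $Y$ has exactly two simple summands, and they must be isomorphic. Then $\ip{PP,A}=5$ and $a^2\ge1+4a$, which is false.

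\step{Step 5: there is a corner $Z$ with $d(Z)^2<5.54$.}
Each of $PX$, $QX$, $XP'$ and $XQ'$ has an endomorphism algebra of dimension at least $3$, so each contains a corner. By Step 3,
\[
PX=X+Y+Z,\qquad QX=X+Y+\tilde Z,
\]
where $Z$ and $\tilde Z$ are simple, one lying in $XP'$ and the other in $XQ'$. By \eqref{eq:sharp} each has weight less than $n-3.72-2y<y$. So neither is isomorphic to $Y$, and
\begin{equation}\label{eq:multone}
\ip{PP,P}=\ip{QQ,Q}=1 .
\end{equation}

Let $\xi\in\{\theta,\tau\}$ be the eigenvalue of $L$ on $Z$, and let $\xi'$ be the other one. The corresponding summands of $A'$ have dimensions $a$ and $b$. So \eqref{eq:eigenvalues} gives $D:=\xi-\xi'=\pm\delta$. Put $t=a/(D-1)$ and $t'=b/(D-1)$, so that $t+t'=D+1$. Then
\begin{equation}\label{eq:latin}
\xi=t'-1,\qquad\xi'=-t,\qquad\lambda=t^2-3t+D,\qquad uv=tt'(tt'-D).
\end{equation}
If $\eta$ is the eigenvalue of $L$ on $Y$, then \eqref{eq:moments} gives
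\[
y(\xi-\eta)=(a-1)\xi+\lambda=tt'(D-2),\qquad y(\xi-\eta)(\eta-\xi')=tt'(tt'-D).
\]
Solving for $y$, and using $w(Z)=a-1-y$, we find
\[
y=\frac{tt'(D-2)^2}{D(D-1)-tt'},\qquad w(Z)=\frac{\lambda(a-D+1)}{D(D-1)-tt'} .
\]

Fix $D$ and let $a$ increase to $(n-1)/2$. Then $\lambda$ increases, since either $t>3/2$ and $t$ increases, or $t<0$ and $t$ decreases. The factor $a-D+1$ is positive and increases. The denominator decreases to $\frac34(D-1)^2-1$, which is positive. Evaluating at $a=(n-1)/2$, we obtain
\[
w(Z)\le\frac{n-5}{6-8(D-1)^{-2}}\le\frac{n-5}{6-8(\delta-1)^{-2}} .
\]
For $7\le n\le8$, the logarithmic derivative of the last expression in $\delta$ is
\[
\frac{2\delta}{n-5}-\frac8{(\delta-1)(3(\delta-1)^2-4)}>1.7-1.2>0 .
\]
Its value at $n=8$ is less than $0.832$. Hence $d(Z)^2<5.54$.

\step{Step 6: $Z\bar Z=1+V$ for some $V\in\{P,Q\}$.}
By Step 1, $Z\bar Z=1+V+T$ with $V\in\{P,Q\}$, and $d(T)<1.54$. Suppose $T\ne0$. Since $Z\subset TZ$, Lemma \ref{lem:tadpole} shows that $T$ is invertible. By Lemma \ref{lem:basic}(2), $d(Z)^2/2$ is an index. It lies in $[2.5,2.77)$, so it is $\varphi^2$, and $d(V)=1+\sqrt5$. Also $TV=V$, so $TX\subset VX$, and therefore $VX=X+Y+TX$. This gives $y=\sqrt5-1<1.24$. But $n\ge4+d(V)>7.23$, so $y>1.26$ by \eqref{eq:sharp}. Hence $T=0$.

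\step{Step 7: the contradiction.}
Equations \eqref{eq:multone} and \eqref{eq:latin} hold with the roles of $P$ and $Q$ exchanged, and we no longer need $a\le b$. So we may take $V=P$. By \eqref{eq:multone}, the vertex of the algebra $1+P$ is a multiple of $\nu$, and \eqref{eq:assoc} holds.

Let $\alpha\colon PX\to X$ be the restriction of the action of $A$ on $X$. Then
\[
L=(\nu\otimes1)(1\otimes\alpha^*),\qquad\alpha\alpha^*=a,\qquad L\alpha^*=\lambda\alpha^* .
\]
Applying \eqref{eq:assoc} to the two copies of $\nu$ in $L^2$ gives
\[
L^2=\lambda L+\frac\lambda{a-1}\,(a-\alpha^*\alpha).
\]
On $Z$ this reads $\xi^2-\lambda\xi=\lambda a/(a-1)$. Comparing with \eqref{eq:quadratic} and \eqref{eq:uv}, we get
\[
\mu(\xi+1)=\frac{av}{a-1}=\frac{\mu b}{a-1}.
\]
But $\xi+1=b/(D-1)$ by \eqref{eq:latin}. So $a=D$, which is impossible since $a\ge3>\delta$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

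\begin{proof}[Proof of Theorem \ref{thm:main}]
For index at most $6\frac15$ this is Fact \ref{fact:known}. For index in $(6\frac15,8)$, the results of \S\ref{sec:reduction} show that either the standard invariant is $\cG(7,1)$ or $\cG(7,2)$, or \eqref{eq:rank3} holds. Proposition \ref{prop:tournament} treats the case $Q=\bar P$. Propositions \ref{prop:sp4}, \ref{prop:haagerup}, \ref{prop:so3} and \ref{prop:none} treat the self-dual case, up to duality.

Conversely, the fourteen listed invariants with index above $6\frac15$ exist and are 1-supertransitive. They are maximal for the following reason. A factorization of an index less than $8$ has a factor $2$ or $\varphi^2$. So $A$ or $A'$ would have a summand that is invertible of order two or has dimension $\varphi$, and none of the fourteen has such a summand.

They are also distinct. The $\cG(7,j)$ have different dimensions at depth two, as do $\cH$ and its dual. The even parts of $\cR(A_{13})$ and $\cR(D_8)$ have seven and five simple objects. Finally, $\cC$ has a triangle-free vertex, whereas $\cR(A_{11})$ does not. All other pairs have different indices.
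\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:indices}]
The index of a non-maximal subfactor is a product of two indices, each at least $2$. The products below $8$ are $8\cos^2(\pi/\ell)$ for $\ell\ge4$, $3\varphi^2$, and $\varphi^4=(1+2\cos\frac{2\pi}{10})^2$. With Theorem \ref{thm:main}, this shows that every index lies in the stated set.

Conversely, a tensor product of two nontrivial irreducible subfactors is 1-supertransitive. This realizes the products just listed. Popa's irreducible subfactors of every index at least $4$ \cite{P93}, tensored with a subfactor of index $2$, realize $[8,\infty)$. The remaining values are realized in Theorem \ref{thm:main}.
\end{proof}

\end{document}
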